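# Scaling limits of random planar maps with arbitrary even face degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniform random bipartite planar maps with prescribed face degrees $2k_1\ge 2k_2\ge\cdots$. Put $\sigma^2=\sum_i k_i(k_i-1)$. We prove that if $\sigma\to\infty$ and each ratio $k_i/\sigma$ converges, then the maps, with distances divided by $\sqrt{2\sigma}$, converge in the Gromov–Hausdorff–Prokhorov topology to an explicit random space. In this generality only subsequential limits were known. We deduce the scaling limits of Boltzmann maps for every weight sequence, and a necessary and sufficient condition for convergence to the Brownian tree. The proof rests on a counting argument for geodesic triangles. It does not use the uniqueness of the Brownian sphere or of the stable gaskets, which are special cases.

*Key words:* random planar maps, prescribed degrees, mobiles, geodesics, scaling limits, Brownian tree.

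## 1. Introduction

A planar map is a finite connected multigraph drawn without crossings on the oriented sphere, up to deformation. The drawing cuts the sphere into faces, and the degree of a face is the length of the walk around it. All our maps are bipartite, so these degrees are even. We regard a map $M$ as its vertex set with the graph distance $d$ and the uniform probability measure, and write $aM$ when distances are multiplied by $a$. Convergence of such spaces is in the Gromov–Hausdorff–Prokhorov topology.

Le Gall [17] and Miermont [23] proved that large uniform quadrangulations converge to the Brownian sphere. Other limits arise from Boltzmann weights. Let $q_k\ge0$, with $q_k>0$ for some $k\ge2$. Let $M_n$ be a rooted and pointed map with $n$ edges, chosen with probability proportional to $\prod_f q_{\deg(f)/2}$, for those $n$ where this is possible. Put $w_0=1$ and $w_k=\binom{2k-1}{k}q_k$. For critical weights with stable tails, Le Gall and Miermont [18] obtained subsequential limits, and Curien, Miermont and Riera [12] proved that the limit is unique.

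Our starting point is a theorem of Janson and Stefánsson [14]. They consider weights $w_k=L(k)k^{-\beta}$ with $L$ slowly varying, $\beta>2$ and $\kappa=\sum kw_k/\sum w_k<1$, and also weights $w_k=(k!)^\alpha$, $\alpha>0$, for which they set $\kappa=0$. They show that $(2(1-\kappa)n)^{-1/2}M_n$ converges to Aldous' tree $\mathcal T_{\mathbf e}$ in the Gromov–Hausdorff sense. They ask what happens for less regular weights, give an example with two large faces, and conjecture that the Brownian tree arises only in special cases.

Given its face degrees, $M_n$ is uniform. So let $\mathbf k=(k_1\ge\dots\ge k_m)$ be positive integers, let $M_{\mathbf k}$ be a uniform rooted map with face degrees $2k_1,\dots,2k_m$, and put
$$n=\sum_i k_i,\qquad \sigma^2=\sum_i k_i(k_i-1),\qquad \theta(\mathbf k)=\Big(\frac{k_1-1}{\sigma},\dots,\frac{k_m-1}{\sigma},0,\dots\Big).$$
Then $\theta(\mathbf k)$ lies in the set $\Theta$ of sequences $\theta_1\ge\theta_2\ge\dots\ge0$ with $\sum\theta_i^2\le1$, which is compact in the product topology. For a sequence of degree sequences, we write $\mathbf k\to\theta$ if $\sigma\to\infty$ and $\theta(\mathbf k)\to\theta$.

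Marzouk [20] proved that $\sigma^{-1/2}M_{\mathbf k}$ is always tight. Building on [3, 17, 23], he proved convergence when $\theta_2=0$, the limit being a Brownian sphere, disk or tree. For general $\theta$ he proved convergence of the coding processes [21]; see also Blanc-Renaudie [4]. Uniqueness of the limit of the maps is left open in [4, 21], and for the related Lévy maps in [16]. We prove it here for every $\theta$.

We first describe the limit. Let $\theta_0=(1-\sum_{i\ge1}\theta_i^2)^{1/2}$ and
$$Y_t=\theta_0\mathbf b_t+\sum_{i\ge1}\theta_i(\mathbf 1\{U_i\le t\}-t),\qquad 0\le t\le1,$$
where the Brownian bridge $\mathbf b$ and the uniform variables $U_i$ are independent. Extend $Y$ periodically and let $t_*$ be the time with $Y_{t_*-}=\inf Y$. Put $X_t=Y_{t_*+t}-Y_{t_*-}$ on $[0,1)$ and $X_t=0$ elsewhere. Let $Z$ be the continuous label process of [21], which given $X$ is a Gaussian field on the looptree coded by $X$. All we need about $Z$ is Theorem 2.1 below.

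For $0\le s<t\le1$, write $s\sim t$ and $t\sim s$ if
$$X_{t-}\in\{X_{s-},X_s\}\quad\text{and}\quad X_u\ge X_{t-}\ \text{ for } s<u<t.$$
With $[s,t]$ and $[t,s]$ denoting the two arcs of the circle, let
$$D^\circ(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\min_{[t,s]}Z\Big),\qquad D^*(s,t)=\inf\sum_{l=1}^J D^\circ(s_l,t_l).$$
The infimum is over finite sequences with $s_1=s$, $t_J=t$, and $t_l=s_{l+1}$ or $t_l\sim s_{l+1}$ for $l<J$. Let $\mathcal S_\theta$ be $[0,1]/\{D^*=0\}$, with the metric $D^*$ and the image of Lebesgue measure.

**Theorem 1.1.** *For every $\theta\in\Theta$, if $\mathbf k\to\theta$, then $(2\sigma)^{-1/2}M_{\mathbf k}\to\mathcal S_\theta$ in distribution.*

For the Boltzmann map $M_n$, let $\mathbf k_n=(k_{n,1},k_{n,2},\dots)$ be its random degree sequence and $\sigma_n$ the corresponding value of $\sigma$.

**Theorem 1.2.** *Consider any weight sequence and any numbers $a_n>0$.*

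1. *If $(2\sigma_n/a_n,\theta(\mathbf k_n))$ converges in distribution to $(\zeta,\theta)\in[0,\infty)\times\Theta$ along a subsequence, then $a_n^{-1/2}M_n\to\sqrt\zeta\,\mathcal S_\theta$ along it. Here $\mathcal S_\theta$ is sampled conditionally on $(\zeta,\theta)$.*
2. *We have $a_n^{-1/2}M_n\to\mathcal T_{\mathbf e}$ if and only if $2k_{n,1}/a_n\to1$ and $2\sigma_n/a_n\to1$ in probability.*

For the weights of [14], $k_{n,1}/n\to1-\kappa$ and $k_{n,2}/n\to0$ in probability, so part (2) contains the theorem of Janson and Stefánsson. The marked vertex is uniform, so pointed convergence follows too. Example 6.1 shows that a single weight sequence can produce every $\mathcal S_\theta$ along subsequences.

As in [12, 17, 23], we approximate a typical geodesic by pieces of geodesics aimed at the marked vertex, and we conclude by Le Gall's rerooting argument [17]. The new step is Proposition 4.2. It concerns points of a typical geodesic from which two geodesics to the marked vertex stay apart for a long time. It shows that one of the two usually follows the typical geodesic for a comparable time, which leaves room for few such points. Its proof uses the slices of [7, 17]. Our coding of triangles is a variant of constructions in [6, 9, 22].

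Section 2 recalls the coding of maps by labeled trees and bounds the labels. Section 3 proves an inequality between generating functions, which Section 4 applies to geodesic triangles. The theorems are proved in Section 5. Section 6 contains concluding remarks, and the Appendix proves two technical lemmas. Throughout, $C$ denotes absolute constants.

## 2. Planar mobiles and labeled trees

Number the faces by $F=\{1,\dots,m\}$ so that face $i$ has degree $2k_i$. This does not change the law of $M_{\mathbf k}$.

We recall the bijection of Bouttier, Di Francesco and Guitter [5]. Given a marked vertex $\rho$, let $\ell(v)=d(v,\rho)$. Place a black vertex in each face, and join it to every corner of that face which is followed, clockwise, by a smaller label. The result is a plane tree, the *mobile*, whose white vertices are the vertices other than $\rho$.

Number the white corners of the mobile $0,\dots,n$ in contour order, with $n\equiv0$, and let $c_i$ be the vertex at corner $i$. The map is recovered by joining each corner to its *successor* without crossing the mobile. The successor is the next corner whose label is smaller by one, or $\rho$ if there is none. Thus the corners of a white vertex correspond to its descending edges. Iterating gives the *successor geodesic* from a corner to $\rho$. With cyclic intervals, it follows that
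$$d(c_i,c_j)\le d^\circ(i,j)+2,\qquad d^\circ(i,j):=\ell(c_i)+\ell(c_j)-2\max\Big(\min_{[i,j]}\ell,\min_{[j,i]}\ell\Big).\tag{2.1}$$

A *bridge* of length $k$ is a sequence of integers $b_0,\dots,b_k$ with $b_0=b_k=0$ and increments at least $-1$. For $S\subseteq F$, an *$S$-tree* is a rooted plane tree whose internal vertices are the elements of $S$, where $i$ has $k_i$ children. It is labeled so that the labels of the children of each internal vertex, minus its own label, are the terms $b_1,b_2,\dots$ of a bridge. Labels are taken up to translation, normally with the root labeled $0$. The *depth* is $h(\tau)=\ell(\text{root})-\min\ell$. Put $n_S=\sum_S k_i$ and $\sigma(S)^2=\sum_S k_i(k_i-1)$.

We identify rooted mobiles with such trees by the bijection of [14], in the labeled form used in [20, 21]. A nontrivial mobile rooted at a corner of $v$ consists of the first black neighbor $i$ of $v$, the mobiles above the $k_i-1$ other neighbors of $i$, and the mobile remaining at $v$. These mobiles become the $k_i$ subtrees of the root $i$.

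The vertices of the tree, in lexicographic order, then correspond to the corners $0,\dots,n$. Its leaves correspond to the last visits to the white vertices. Let $X(j)$ be the sum of (outdegree $-\,1$) over the first $j$ vertices. For $i\le j$,
$$c_i=c_j\iff X(i)=X(j)=\min_{i\le l\le j}X(l).\tag{2.2}$$

The $F$-trees correspond to pointed maps with a distinguished edge. So $M_{\mathbf k}$, with a uniform marked vertex, is coded by a uniform $F$-tree. The following is proved in [21, Section 7]; see also [16, Section 2].

**Theorem 2.1 (Marzouk).** *If $\mathbf k\to\theta$, then*
$$\Big(\sigma^{-1}X(\lfloor nt\rfloor),\ (2\sigma)^{-1/2}\big(\ell(c_{\lfloor nt\rfloor})-\ell(c_0)\big)\Big)_{0\le t\le1}\longrightarrow(X,Z)$$
*in distribution, and the law of the limit depends only on $\theta$. The first coordinate, extended by zero outside $[0,1]$, converges in the Skorohod topology, and the second converges uniformly.*

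### 2.1. Distribution of labels in a uniform tree

We use a classical maximal inequality, due to Garsia. If real numbers $x_i$ are put in uniformly random order, then
$$\Big\|\max_j|x_1+\dots+x_j|\Big\|_4\le\Big|\sum x_i\Big|+C\Big(\sum x_i^2\Big)^{1/2}.\tag{2.3}$$
To see this, order them by independent uniform times $U_i$. Apply the Doob and Marcinkiewicz–Zygmund inequalities to the martingale $(1-t)^{-1}\sum x_i(\mathbf 1\{U_i\le t\}-t)$ on $[0,1/2]$, and reverse time for $[1/2,1]$.

In a uniform $S$-tree, read the numbers (outdegree $-\,1$) cyclically, starting from a uniform vertex. By the cycle lemma they are in uniformly random order. Their sum is $-1$ and the sum of their squares is $\sigma(S)^2+1$.

**Lemma 2.2.** *A uniform bridge $b$ of length $k$ satisfies $\mathbb Eb_i=0$ and $\mathbb E(\max b-\min b)^8\le Ck^4$. For every integer $j\ge0$ and every $s>0$,*
$$\mathbb P(\min b\le-j-s)\le 6s^{-3}\,\mathbb E\sum_{i=1}^k(-b_i-j)_+.\tag{2.4}$$

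*Proof.* The increments are exchangeable, so $\mathbb Eb_i=0$. Replace each increment $x$ by a down step followed by $x+1$ up steps. This gives a simple random walk bridge of length $2k$ conditioned to start with a down step. Its down steps start at the heights $b_0,\dots,b_{k-1}$. The reflection principle gives the moment bound.

Give each step weight $t$, and let $z=t(1+z^2)$ count first passages one level down. Walks with displacement $u$ are counted by $Uz^{|u|}$, where $U=(1-4t^2)^{-1/2}$ and $tU=z/(1-z^2)$. For $u\ge1$, the bridges with $\min b\le-u$ are those whose walk hits $-u-1$, so they are counted by $tUz^{2u+1}$. For $v\ge1$, bridges with a marked $i$ such that $b_i=-v$ are counted by
$$t\,Uz^{v-1}\,t\,Uz^{v+1}=\sum_{u\ge v}tUz^{2u+1}.$$
With $J=-\min b$, this says that $\mathbb E\#\{i:b_i=-v\}=\mathbb E(J-v+1)_+$. Multiplying by $v-j$ and summing over $v>j$ gives at least $\mathbb E(J-j)_+^3/6$, and (2.4) follows. ∎

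Let $\Lambda$ be the maximum, over all leaves, of $\sum(k_i-1)$ taken over the ancestors $i$ of the leaf.

**Lemma 2.3.** *In a uniform $S$-tree, $\|\Lambda\|_4\le C\sigma(S)$ and $\|\max|\ell|\|_8\le C\sigma(S)^{1/2}$.*

*Proof.* We may assume $\sigma(S)>0$. The number of vertices branching off to the right of an ancestral line is a value of $X(\cdot)$. The same holds on the left for the mirror image of the tree. So (2.3) gives the first bound.

For the second, start at the root and repeatedly move to the first child whose subtree has the largest value of $\sigma$, until a leaf is reached. Given the unlabeled tree, the label increments along this path are independent and centered. By Lemma 2.2 and Burkholder's inequality, the largest absolute label of a child of a path vertex has $L^8$ norm at most $C\|\Lambda\|_4^{1/2}\le C_0\sigma(S)^{1/2}$.

The subtrees branching off the path are uniform given their face sets $S_j$. Also $\sigma(S_j)^2\le\sigma(S)^2/2$, so $\sum\sigma(S_j)^4\le\sigma(S)^4/2$. Hence, if the bound holds with constant $C_1$ for all proper subsets of $S$, it holds for $S$ with constant $C_0+2^{-1/8}C_1$. The result follows by induction with $C_1=C_0/(1-2^{-1/8})$. ∎

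**Lemma 2.4.** *For $h>0$, the subtree above a uniform vertex of a uniform $S$-tree has depth at least $h$ with probability at most $Ch^{-2}$.*

*Proof.* Let $x_1,x_2,\dots$ be the numbers (outdegree $-\,1$) read from that vertex. The subtree is coded by $V_j=1+x_1+\dots+x_j$, stopped when it hits $0$. The unread numbers sum to $-V_j$, so $V$ is a nonnegative supermartingale.

We use the usual proof of Burkholder's weak type inequality. For $x\ge1$, the supermartingale $V'=V\wedge x$ satisfies
$$\mathbb E(V'_{j+1}-V'_j)^2\le\mathbb E(x-V'_{j+1})^2-\mathbb E(x-V'_j)^2.$$
So the sum of its squared increments has mean at most $2x$. Moreover $\mathbb P(V'\ne V)\le1/x$. The face set $S'$ of the subtree therefore satisfies $\mathbb P(\sigma(S')\ge x)\le3/x$.

Given $S'$, the subtree is uniform. By Lemma 2.3, the required probability is at most $\mathbb E\min(1,C\sigma(S')^4h^{-8})\le Ch^{-2}$. ∎

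## 3. Ladder excursions in labeled trees

In this section and the next, we assume that all $k_i\ge2$. Generating functions belong to the algebra $\mathbb R[\xi_1,\dots,\xi_m]/(\xi_1^2,\dots,\xi_m^2)$, and an object with face set $S$ has weight $\prod_{i\in S}\xi_i$. Products thus count tuples with disjoint face sets. We write $[S]A$ for a coefficient, and $A\preceq B$ if $[S]A\le[S]B$ for every $S\subseteq F$.

A *chain* is a labeled tree with a marked leaf, and its *spine* is the path from the root to that leaf. A tree or a chain can be grafted on the marked leaf. Each chain is uniquely a concatenation of *beads*, that is, chains whose spine has one edge. Let $R$, $G$ and $K$ count trees, chains and beads. Then $G=1/(1-K)$, and by the cycle lemma,
$$[S]G=(n_S-|S|+1)[S]R=\frac{n_S!}{(n_S-|S|)!}\prod_{i\in S}\binom{2k_i-1}{k_i}.\tag{3.1}$$

Let $R_h$ count trees of depth at least $h$. The product $GR$ counts trees with a marked vertex, and at least half of the vertices are leaves. With Lemma 2.4, this gives
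$$GR\preceq2G,\qquad GR_h\preceq Ch^{-2}G.\tag{3.2}$$

An *excursion* is a chain $E$ whose spine labels are nonnegative, except for the last one, which equals $-a(E)<0$. A *descent* is a concatenation of zero or more excursions. Equivalently, it is a chain whose last spine label is smaller than all earlier ones. Let $H$ count excursions, so that $W=1/(1-H)$ counts descents.

In a tree $\tau$ of positive depth, follow the ancestral line of the first vertex of minimal label, and cut at the first negative label. This writes $\tau$ as an excursion $E(\tau)$ with a tree of depth $h(\tau)-a(E(\tau))$ grafted on it. Put
$$\psi_\delta(\tau)=\min\Big(1,\ \frac{a(E(\tau))}{\delta}+\mathbf 1\{h(E(\tau))\ge\delta\}\Big).$$
Let $Q_{\delta,\varepsilon}$ count the trees of depth at least $\varepsilon$, with the extra weight $\psi_\delta$.

**Proposition 3.1.** *For $0<\delta\le\varepsilon$, we have $W^3Q_{\delta,\varepsilon}\preceq C\sqrt\sigma\,\delta^{-1}\varepsilon^{-2}G$.*

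We first prove a lemma. Let $H'$ count excursions with the extra weight $a(E)$, and let $H_\delta$ count excursions of depth at least $\delta$.

**Lemma 3.2.** *For every $\delta>0$,*
$$W^2\preceq G,\qquad WH'G\preceq C\sqrt\sigma\,G,\qquad WH_\delta G\preceq C\sqrt\sigma\,\delta^{-1}G.$$

*Proof.* We use the Wiener–Hopf factorization [13, Chapters XII and XVIII]. Splitting a chain at the first minimum of its spine writes it as a descent followed by a chain with nonnegative spine labels. Mark the final label by a Laurent variable, take logarithms and compare negative powers. This gives
$$\log W=\sum_{j\ge1}\frac1j[K^j]_-,\tag{3.3}$$
where $[\cdot]_-$ keeps the chains with negative final label.

A bead consists of a face, a bridge $b$ of length $k$, a marked child $i$, and a list of $k-1$ trees. If $i<k$, replace $b$ by its cyclic shift $b_{i+\cdot}-b_i$ and $i$ by $k-i$, keeping the list. This involution changes the sign of the final label, which is zero when $i=k$. Hence $[K^j]_-\preceq K^j/2$, and $W^2\preceq G$ follows from (3.3).

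The series $WH'G$ counts chains weighted by minus their smallest spine label. Lemma 2.3 gives the second bound, since $\sigma(S)\le\sigma$.

For the third, call a bead *large* if its bridge has range at least $\delta/2$, or one of its trees has depth at least $\delta/2$. The involution preserves this property, and every excursion of depth at least $\delta$ contains a large bead. Use the subscript $0$ for series of objects without large beads, and put $P=G_0(K-K_0)$. Then $G_0P^j$ counts chains with exactly $j$ large beads. Applying (3.3) to both $W$ and $W_0$, we get
$$1+W(H-H_0)=\frac W{W_0}=\exp\sum_{j\ge1}\frac1j[K^j-K_0^j]_-\preceq\Big(\frac G{G_0}\Big)^{1/2}=(1-P)^{-1/2}.$$
The coefficient of $P^j$ in $(1-P)^{-3/2}$ is $\prod_{i\le j}(1+\frac1{2i})\le\sqrt{2j+1}$. Therefore
$$WH_\delta G\preceq G_0\big((1-P)^{-3/2}-(1-P)^{-1}\big)\preceq\sum_j\sqrt{2j}\,G_0P^j.$$

By Jensen's inequality, it remains to show that a uniform chain with any given face set has at most $C\sigma\delta^{-2}$ large beads on average. Let $K'$ count beads with the extra weight $k-1$. Lemma 2.2 and a union bound give $K-K_0\preceq K'(C\delta^{-2}+R_{\delta/2})$. The bound on $\Lambda$ gives $GK'G\preceq C\sigma G$. By (3.2), we conclude that $G(K-K_0)G\preceq C\sigma\delta^{-2}G$, as required. ∎

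*Proof of Proposition 3.1.* Trees with $a(E(\tau))\le\varepsilon/2$ contribute at most $(\delta^{-1}H'+H_\delta)R_{\varepsilon/2}$ to $Q_{\delta,\varepsilon}$.

Any other tree consists of a chain with nonnegative spine labels, ending at some label $j$, followed by a tree whose root bridge satisfies $\min b\le-j-\varepsilon/2$. Fix the chain, the root face of this tree and the list of its subtrees. By (2.4), the number of such bridges is at most $48\varepsilon^{-3}\sum_{b,i}(-b_i-j)_+$.

A pair $(b,i)$ with a nonzero term extends the chain to an excursion with $a=-b_i-j$, and the $i$th subtree is left over. The excursion and this subtree determine all the data. Since $\psi_\delta\le1$, we obtain
$$Q_{\delta,\varepsilon}\preceq(\delta^{-1}H'+H_\delta)R_{\varepsilon/2}+48\varepsilon^{-3}H'R.$$
Multiply by $W^3\preceq WG$, then apply Lemma 3.2 and (3.2). ∎

## 4. Geodesic triangles

Let $x,y,\rho$ be independent uniform vertices of $M=M_{\mathbf k}$. There are $n-m+2\ge n/2$ vertices, and at most $n$ ways to distinguish an edge. So each unrooted, face-numbered value of $(M,x,y,\rho)$ has probability at most
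$$\frac{n}{(n-m+2)^2\,[F]R}\le\frac2{[F]G}.\tag{4.1}$$

The *skeleton* is what remains after repeatedly deleting vertices of degree one other than $x,y,\rho$. Its *nodes* are $x,y,\rho$ and its vertices of degree at least three. The nodes divide the skeleton into paths, called *branches*.

We call $(M,x,y,\rho)$ *generic* if $x,y,\rho$ are distinct leaves of the skeleton, and the branch lengths satisfy no nontrivial linear relation with coefficients in $\{0,\pm1,\pm2\}$. The next lemma, proved in the Appendix, will allow us to consider only generic maps.

**Lemma 4.1.** *Fix $m\ge2$ and $t_1\ge\dots\ge t_m>0$, and let $k_i=\lceil Nt_i\rceil$. Then $(M,x,y,\rho)$ is generic with probability tending to $1$ as $N\to\infty$.*

A *triangle* is a map with an outer face, whose boundary walk is divided by three *apexes* into three *sides*, each of them the unique geodesic between its ends. Its inner faces are numbered by a subset of $F$ and have the prescribed degrees. Two sides meet exactly in an initial segment from their common apex, called a *tail*. Removing the tails leaves the *reduced* triangle, which is a single vertex or has a simple boundary.

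In a generic map, geodesics between nodes are unique. The union $\Gamma$ of the three geodesics between $x,y,\rho$ is therefore either a tripod or a cycle with three pendant paths. In the second case, cut $M$ along $\Gamma$. The two faces of $\Gamma$ give two maps $T_1,T_2$ with simple boundaries.

Each pendant path is cut open in one of these maps, where its tip is taken as an apex. In the other map, its base is taken as the apex. Adding the path there as a tail gives maps $T_1^+,T_2^+$ whose sides are copies of the three whole geodesics. The added tails are the shortest ones that make the side lengths agree. Thus **the pair $(T_1,T_2)$ determines $(M,x,y,\rho)$**.

Call the apexes of $T_i$ again $x,y,\rho$, and define its skeleton and nodes as above. Two distinct simple paths between the same nodes of $T_i$ have different lengths. Indeed, they project to walks in $M$ made of whole branches, each used at most twice. Their symmetric difference contains a cycle, while the edges duplicated within $T_i$ form a forest. So some branch is used a different number of times by the two walks.

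In particular, $T_1$ and $T_2$ are reduced triangles. Moreover, in $M$ and in each $T_i$, a skeleton vertex with two descending edges toward $\rho$ is not a node, so it has no other skeleton edge. This gives:

> **(U)** A skeleton vertex has at most two descending edges. A geodesic from it to $\rho$ is, from its second vertex on, the unique geodesic to $\rho$.

Let $T$ be $T_1$ or $T_2$. Label it by its own distance to $\rho$, and let $\gamma$ be its side from $x$ to $y$. A *peak* is an interior vertex $p$ of $\gamma$ whose two neighbors on $\gamma$ have smaller labels. By (U), there are exactly two geodesics from $p$ to $\rho$, and they start along $\gamma$ in opposite directions. The *run* $r(p)$ is the larger of the two distances for which they follow $\gamma$. These segments are edge-disjoint for different peaks of $T$, so
$$\sum_{p\text{ peak of }T}r(p)\le d(x,y).\tag{4.2}$$

Consider the mobile of $(T,\rho)$, treating the outer face as an ordinary face, and hang it from the black vertex of that face. A peak $p$ is a child of this vertex. Let $\tau(p)$ be the mobile formed by $p$ and its descendants, and put $h(p)=h(\tau(p))$.

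The outer black vertex has a neighbor of label $1$, which is not a peak. Start the contour at a corner of this neighbor, so that no successor geodesic from $\tau(p)$ wraps around. Let $\tau'$ be the mobile formed by a white vertex $w$ of $\tau(p)$ and its descendants. Suppose that it is nontrivial and occupies the corners $i',\dots,j'$.

The successor geodesic from $i'$ stays in $\tau'$ down to the minimal label of $\tau'$. The one from $j'$ leaves $\tau'$ at once and does not return. They first meet again at label $\ell(w)-h(\tau')-1$, and they do not cross the mobile. So they bound a disk, the *slice* of $\tau'$, whose faces are the black vertices of $\tau'$. The successor construction recovers the slice from $\tau'$. In particular, the two geodesics from $p$ merge after $h(p)+1$ steps.

Maps that are not generic, or for which $\Gamma$ is a tripod, are considered to have no peaks. The main estimate of the paper is the following.

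**Proposition 4.2.** *For $0<\delta\le\varepsilon/2$, the expected number of peaks $p$ of $T_1$ and $T_2$ with $h(p)\ge\varepsilon$ and $r(p)\le\delta$ is at most $C\sqrt\sigma\,\delta\varepsilon^{-2}$.*

Before proving it, we count triangles.

**Lemma 4.3.** *The generating function of reduced triangles, with named apexes in a given cyclic order, is $\preceq W$.*

*Proof.* We construct an injection into descents that preserves the face set. The single vertex goes to the trivial descent.

Otherwise, call the apexes $x,y,z$, and write the lengths of the sides $xy,xz,yz$ as $s+t$, $s+u$, $t+u$. By parity and uniqueness of the sides, $s,t,u$ are positive integers. Let $w$ be the vertex of the side $xy$ at distance $s$ from $x$.

Fix $N>2n$. Add a vertex $o$ in the outer face, and join it to $x$ and $y$ by new paths of lengths $N-s-u$ and $N-t-u$. The distance from $o$ to an old vertex $v$ is
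$$\ell(v)=N-u+\min\big(d(v,x)-s,\ d(v,y)-t\big),$$
where $d$ is the distance in the triangle. Each of $z$ and $w$ has exactly two geodesics to $o$, and these bound the two new faces $f_z$ and $f_w$.

Consider the mobile of the new map pointed at $o$. In it, $z$ and $w$ have degree two, and all other white neighbors of $f_z$ and $f_w$ are leaves. Delete $f_z$, $f_w$ and these leaves. What remains is a mobile in which $z$ and $w$ are leaves. Rooting it at $z$ and marking $w$ gives a chain.

Since $\ell(z)=N$, the chain determines the deleted parts, and hence the new map. Erasing the edges between $f_z$ and $f_w$ recovers the triangle. So the construction is injective.

The spine labels of the chain are those of the white vertices on the mobile path from $z$ to $w$, possibly repeated, with $w$ occurring once. Close this path to a Jordan curve through $f_w$, $o$ and $f_z$. The two edges at $o$ lie on opposite sides of the curve.

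A white vertex $v$ on the path has a corner on each side, and successor geodesics do not cross the curve. Hence $v$ has one geodesic to $o$ through $x$ and one through $y$. It follows that
$$2(\ell(v)-\ell(w))=d(v,x)+d(v,y)-(s+t)\ge0.$$
Equality puts $v$ on the unique geodesic from $x$ to $y$, at distance $s$ from $x$, so that $v=w$. Thus the chain is a descent. ∎

*Proof of Proposition 4.2.* Fix an integer $1\le r\le\delta$. Consider a peak $p$ of $T\in\{T_1,T_2\}$ with $r(p)=r$ and $h(p)\ge\varepsilon$. Let $\alpha$ and $\beta$ be its geodesics to $\rho$, starting toward $x$ and $y$ respectively. At the cost of a factor $2$, assume that $\beta$ realizes the run. It leaves $\gamma$ at a vertex $z$ of label $\ell(p)-r$.

*Step 1: where to cut.* Let $\tau_0=\tau(p)$, and let $\tau_{l+1}$ be the tree left when the excursion $E_l=E(\tau_l)$ is removed from $\tau_l$. Call $l\ge0$ *admissible* if all labels in $E_0,\dots,E_{l-1}$, read in $T$, exceed $\ell(p)-r$. In that case $h(\tau_l)\ge\varepsilon-r\ge\varepsilon/2$.

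The last admissible index $L$ satisfies
$$a(E_0)+\dots+a(E_{L-1})+h(E_L)\ge r.$$
So either $h(E_L)\ge r/2$, or the other terms sum to at least $r/2$. In both cases,
$$\sum_{l\text{ admissible}}\psi_{r/2}(\tau_l)\ge1.\tag{4.3}$$

*Step 2: two new triangles.* Fix an admissible $l$, and let $w$ be the root of $\tau_l$. Let $\tau_0$ and $\tau_l$ occupy the corners $[i,j]$ and $[i',j']$. The vertex $w$ has two descending edges, so it lies on a cycle and belongs to the skeleton. By (U), its only geodesics to $\rho$ are the successor geodesics from $i'$ and $j'$.

All labels on $[i,i']\cup[j',j]$ exceed $\ell(p)-r$. Hence the successor geodesics from $i$ and $i'$ have merged by the time they reach label $\ell(p)-r$, and so have those from $j'$ and $j$. Name the geodesics from $w$ as $\alpha'$ and $\beta'$, so that they merge with $\alpha$ and $\beta$ respectively. Then $\beta'$ joins $\beta$ at a vertex $q$ of $\gamma[p,z]$. If $l=0$, then $q=w=p$. If $l\ge1$, then $w\notin\beta$ by (U), so $\ell(q)<\ell(w)<\ell(p)$.

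Let $\pi$ be the path from $q$ up to $w$ along $\beta'$, and then down to $\rho$ along $\alpha'$. Define two submaps of $T$:

- $A$ is enclosed by $\gamma[x,q]$, the path $\pi$ and the side $\rho x$;
- $B$ is enclosed by $\gamma[z,y]$, the side $y\rho$ and $\beta[z,\rho]$.

The slice of $\tau_l$ lies in the slice of $\tau_0$ and has the same tip. Thus $A$ consists of the part of $T$ on the $x$ side of $\alpha$, together with the difference of these two slices. Every inner face of $T$ lies in exactly one of $A$, $B$ and the slice of $\tau_l$.

We claim that $A$ and $B$ are triangles. Their sides other than $\pi$ are unique geodesics already in $T$. If $l=0$, then $\pi=\alpha$ is the unique geodesic in $A$, because the first edge of $\beta$ is not in $A$.

If $l\ge1$, the mobile path from $p$ to $w$ runs inside $A$. It separates $q$ from $\rho$, since $p,q,w,\rho$ occur in this order on the boundary. Every path from $q$ to $\rho$ in $A$ therefore visits a white vertex $v$ of this mobile path. By construction $\ell(v)\ge\ell(w)$, with equality only for $v=w$. So the length of the path is at least
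$$(\ell(v)-\ell(q))+\ell(v)\ge2\ell(w)-\ell(q)=|\pi|.$$
Equality forces it to consist of two descending paths from $w$. The one to $q$ follows $\beta'$. The one to $\rho$ then follows $\alpha'$, because a shortest path is simple. This proves the claim.

*Step 3: reconstruction.* The triangle $B$ can have a tail only at $\rho$. The same holds for $A$ if $l\ge1$, and we then record $d(p,q)\in\{1,\dots,r\}$. If $l=0$, then $A$ also has a tail at $p$, and we record its length, which lies in $\{1,\dots,r\}$. The record thus takes at most $2r$ values.

We show that $r$, the record, $\tau_l$ and the reduced forms of $A$ and $B$ determine $(T,p,l)$. They determine $A$ and $B$ up to the lengths of the tails at $\rho$, which we take very long. They also determine the position of $p$ in $A$. Since $\alpha\subseteq A$, we have $\ell(q)=d_A(p,\rho)-d(p,q)$. The vertex $w$ lies on $\pi$ at distance $(|\pi|-\ell(q))/2$ from $q$, and this number does not depend on the tail at $\rho$.

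Now attach the slice of $\tau_l$ to $A$ at $w$. One of its sides is glued along $\pi$ toward $\rho$. The other is glued along $\pi$ as far as $q$, is left free for the next $r-d(p,q)$ edges, and is then glued along the side $z\rho$ of $B$. Beyond the tip of the slice, glue $A$ to $B$. The result is $T$ with a tail at $\rho$, which we remove.

*Step 4: counting.* The marked map is determined by $T$ and the other member of $\{T_1,T_2\}$. So a marked map with a peak and an admissible index is coded by three reduced triangles, the tree $\tau_l$, the record, and two binary choices. The face sets of these objects partition $F$.

By (4.3), Lemma 4.3 and Proposition 3.1, the number of marked maps with a distinguished peak of run $r$ and depth at least $\varepsilon$ is at most
$$8r\,[F]\big(W^3Q_{r/2,\varepsilon/2}\big)\le C\sqrt\sigma\,\varepsilon^{-2}\,[F]G.$$
Sum over $r\le\delta$ and use (4.1). ∎

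## 5. Proofs of Theorems 1.1 and 1.2

For $\lambda>0$ and vertices $x,y\ne\rho$, define
$$d_\lambda(x,y)=\min\sum_{l=1}^J\big(d^\circ(i_l,j_l)+\lambda\big),$$
using the mobile of $(M,\rho)$. The minimum is over $J\ge1$ and corners with $c_{i_1}=x$, $c_{j_l}=c_{i_{l+1}}$ and $c_{j_J}=y$. The penalty $\lambda$ limits the number of terms, which will allow us to pass to the limit.

**Proposition 5.1.** *Suppose that all $k_i\ge2$, that $0<\eta\le e^{-8}$, and that $\lambda=\eta\sqrt\sigma\ge1$. For independent uniform vertices $x,y,\rho$,*
$$\mathbb E\big[d_\lambda(x,y);\ (M,x,y,\rho)\text{ generic}\big]\le\mathbb E\,d(x,y)+C\sqrt{\frac{\sigma}{\log(1/\eta)}}.$$

We also need the following lemma, proved in the Appendix.

**Lemma 5.2.** *Suppose that the convergence in Theorem 2.1 holds almost surely. Then, almost surely, the following hold for all $s<t$.*

1. *If corners $i,j$ satisfy $c_i=c_j$ and $(i/n,j/n)\to(s,t)$ along a subsequence, then $s\sim t$.*
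2. *If $(2\sigma)^{-1/2}d(c_{\lfloor n\cdot\rfloor},c_{\lfloor n\cdot\rfloor})$ converges uniformly to a continuous pseudometric $D$, and $s\sim t$, then $D(s,t)=0$.*

*Proof of Theorem 1.1.* Let $\mathbf k\to\theta$. The number of leaves of the coding tree tends to infinity. Apply (2.3) to the centered indicators of the leaves. It shows that the empirical measure of their positions, divided by $n$, converges in probability to Lebesgue measure. So the positions of $x$ and $y$ converge to independent uniform variables $U,V$, independent of the limit of the tree.

Since $(M,x,y)$ and $(M,x,\rho)$ have the same law, Theorem 2.1 gives
$$(2\sigma)^{-1/2}d(x,y)\longrightarrow Z_U-\min Z\quad\text{in distribution}.\tag{5.1}$$
By Lemma 2.3, the expectations also converge, to a finite limit.

We first show that
$$\mathbb E D^*(U,V)\le\mathbb E(Z_U-\min Z).\tag{5.2}$$
This statement depends only on $\theta$, so we may choose the sequence $\mathbf k\to\theta$. Finite positive vectors of Euclidean norm $1$, with at least two entries, are dense in $\Theta$: truncate $\theta$, shrink it slightly, and add many equal small entries. By Lemma 4.1 and a diagonal choice, there is a sequence $\mathbf k\to\theta$ with all $k_i\ge2$ along which the marked map is generic with probability tending to $1$.

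By Skorohod's theorem, assume that the coding processes, the positions of $x,y$ and the indicator of genericity converge almost surely. Fix $\eta$ and let $\lambda=\eta\sqrt\sigma$.

Along any subsequence on which $\sigma^{-1/2}d_\lambda(x,y)$ is bounded, the optimal $J$ is bounded. Pass to a further subsequence on which $J$ is constant and all the rescaled corners converge. The rescaled $d^\circ$ converges uniformly to $D^\circ$. By Lemma 5.2(1), corners of the same vertex have limits that are equal or related by $\sim$. Hence
$$D^*(U,V)\le\liminf\,(2\sigma)^{-1/2}d_\lambda(x,y).$$
Fatou's lemma and Proposition 5.1 give (5.2) up to an error $C/\sqrt{\log(1/\eta)}$. Let $\eta\to0$.

Now take an arbitrary sequence $\mathbf k\to\theta$. By (2.1) and Theorem 2.1, the rescaled distances between corners are asymptotically equicontinuous in probability. Along a subsequence, they converge uniformly to a continuous pseudometric $D\le D^\circ$, jointly with the coding processes. Lemma 5.2(2) and the triangle inequality give $D\le D^*$.

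By (5.1), $\mathbb ED(U,V)=\mathbb E(Z_U-\min Z)$. So (5.2) forces $D(U,V)=D^*(U,V)$ almost surely. Both pseudometrics are continuous, and thus $D=D^*$ for every subsequential limit. Uniform convergence of the distances and convergence of the empirical measure of the leaves give the Gromov–Hausdorff–Prokhorov convergence. ∎

It remains to prove the proposition.

*Proof of Proposition 5.1.* Let $N_\varepsilon$ be the number of peaks of $T_1$ and $T_2$ with $h(p)\ge\varepsilon$. We claim that every generic map satisfies
$$d_\lambda(x,y)\le d(x,y)+10\varepsilon(N_\varepsilon+1)\qquad\text{for }\varepsilon\ge\lambda.\tag{5.3}$$

By (U), a geodesic of $M$ from a skeleton vertex to $\rho$ is the successor geodesic of the corner given by its first edge. Suppose that two such geodesics, from corners $i$ and $j$, coincide from label $\mu$ downward. If $\mu\ge1$, they share a corner of label $\mu$, so one of the arcs between $i$ and $j$ has all labels at least $\mu$. Therefore, also when $\mu=0$,
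$$d^\circ(i,j)\le\ell(c_i)+\ell(c_j)-2\mu.\tag{5.4}$$
If $\Gamma$ is a tripod, this gives $d_\lambda(x,y)\le d(x,y)+\lambda$.

Otherwise, let $\gamma$ be the geodesic from $x$ to $y$. Let $f(t)$ and $f_i(t)$ be the distances from $\gamma(t)$ to $\rho$ in $M$ and in $T_i^+$. Projection to $M$ shows that $f\le f_i$.

Conversely, by uniqueness, a geodesic from $\gamma(t)$ to $\rho$ follows $\gamma$, then possibly crosses one face of $\Gamma$, and then follows one of the other two geodesics of $\Gamma$. If it crosses a face, it lifts to the corresponding triangle. If not, it leaves $\gamma$ at the base of a pendant path, and it lifts to the triangle in which that path is not cut open. Thus $f=\min(f_1,f_2)$.

Cut $\gamma$ at the peaks counted by $N_\varepsilon$. The function $f_1-f_2$ is even-valued and has increments in $\{0,\pm2\}$. So each piece can be cut at most once more, at a zero of this function, to obtain the following. There are at most $2(N_\varepsilon+1)$ pieces $[s,t]$, and each has an index $i$ with $f_i=f$ at both ends.

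Fix such a piece. For each of its edges, consider the geodesic to $\rho$ in $T_i^+$ that starts by descending that edge. For two consecutive edges, these geodesics coincide below the common vertex, unless that vertex is a peak. At a peak, they merge within $\lceil\varepsilon\rceil$ steps. Hence they all coincide from the label
$$\mu=\max\Big(0,\ \min_{[s,t]}f_i-\lceil\varepsilon\rceil\Big)$$
downward. The first and last of them contain geodesics from $\gamma(s)$ and $\gamma(t)$, which project to geodesics of $M$. Since $f_i$ is $1$-Lipschitz, (5.4) provides corners at $\gamma(s)$ and $\gamma(t)$ with $d^\circ\le t-s+4\varepsilon$. Summing over the pieces proves (5.3).

Put $L=\frac12\log(1/\eta)\ge4$. Average (5.3) over $\varepsilon\in[\eta\sqrt\sigma,\sqrt{\eta\sigma}]$ with the probability measure $d\varepsilon/(L\varepsilon)$. By Proposition 4.2, the peaks with $r(p)\le\varepsilon/\sqrt L$ contribute at most $C\sqrt{\sigma/L}$ to the expectation of $\varepsilon N_\varepsilon$. By (4.2), the other peaks contribute to its average at most
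$$\frac1L\int_0^\infty\#\{p:r(p)>\varepsilon/\sqrt L\}\,d\varepsilon\le\frac{2d(x,y)}{\sqrt L}.$$
Finally, $\mathbb Ed(x,y)\le C\sqrt\sigma$ by Lemma 2.3, and $\varepsilon\le\sqrt{\eta\sigma}\le\sqrt{\sigma/L}$. ∎

### 5.1. Boltzmann maps

Theorem 1.1 and a diagonal argument show that the law of $\mathcal S_\theta$ is continuous in $\theta$. We next determine when it is a tree.

**Lemma 5.3.** *If $\theta_1=1$, then $\mathcal S_\theta$ has the law of $\mathcal T_{\mathbf e}$. Otherwise it is almost surely not a real tree.*

*Proof.* A map with one face is a uniform plane tree, so the first statement follows from Aldous' theorem [1].

If $\theta_1<1$ and $\theta_2=0$, then by [20] the limit is a multiple of a Brownian sphere or disk. These are homeomorphic to the sphere and the disk [2, 19].

Suppose that $\theta_2>0$. The enumeration of annular maps in [8, Section 9.3], see also [10, Section 2], gives the following. The shortest cycle separating faces $1$ and $2$ has length $2g$ with probability proportional to
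$$g\binom{2k_1}{k_1+g}\binom{2k_2}{k_2+g}.$$
Hence $g/\sqrt\sigma$ converges to a Rayleigh variable. Such a cycle is isometrically embedded, since a shortcut would produce a shorter separating cycle. So $\mathcal S_\theta$ contains a circle of positive length. ∎

*Proof of Theorem 1.2.* First, $\sigma_n\to\infty$ in probability. If $w_1=0$, then $\sigma_n^2\ge n$. If $w_1>0$, fix the list of the $k_i\ge2$, and let $e$ be their sum. By the cycle lemma, the total weight of the maps with this list is asymptotic to a constant times $n^ew_1^n$. Only finitely many lists have $\sigma$ below a given bound, and they are outweighed by any list of positive weight with larger $e$.

Part (1) now follows by applying Skorohod's theorem to the degree sequences and Theorem 1.1 conditionally on them. Together with Lemma 5.3, it gives sufficiency in (2).

For necessity, take a subsequential limit $(\zeta,\theta)$ in the compact space $[0,\infty]\times\Theta$. By Lemma 5.3, $\mathcal S_\theta$ has positive diameter, so convergence to $\mathcal T_{\mathbf e}$ forces $0<\zeta<\infty$. Then $\sqrt\zeta\,\mathcal S_\theta$ has the law of $\mathcal T_{\mathbf e}$, so $\theta_1=1$ almost surely. Comparing the first two moments of the diameters gives $\mathbb E\sqrt\zeta=\mathbb E\zeta=1$, and hence $\zeta=1$. ∎

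## 6. Conclusions

Theorem 1.1 applies to any random bipartite map that is uniform given its face degrees. For example, the Lévy maps of Kortchemski and Marzouk [16] are defined as subsequential limits, under the assumption that the rescaled exchangeable coding walks converge. By Kallenberg's criterion [15, Chapter 16], the rescaled ordered jumps and the sum of their squares then converge jointly. So Theorem 1.1 makes the subsequence unnecessary, with or without a Gaussian component.

The next example returns to the question of Janson and Stefánsson. It shows that their condition (C2), that $\sum w_kx^k$ has radius of convergence zero, puts no restriction on the limit.

**Example 6.1.** Choose finite positive unit vectors $\theta^{(j)}\in\Theta$, each with rationally independent entries, that accumulate at every point of $\Theta$. We define weights in stages, starting from $n_0=1$.

At stage $j$, let $k_i=\lceil N\theta^{(j)}_i\rceil$ and $n_j=\sum k_i$. Take $N$ so large that all $k_i>n_{j-1}$ and that $\theta(\mathbf k)$ is within $1/j$ of $\theta^{(j)}$ in each coordinate. By rational independence, for large $N$ the only solution of $\sum c_ik_i=n_j$ in nonnegative integers is $c_i\equiv1$.

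Put $w_{k_i}=A_j^{k_i}$, and let all weights not assigned at any stage be zero. Later stages do not affect $M_{n_j}$. If $A_j\ge j$ is large enough, then $M_{n_j}$ has degree sequence $\mathbf k$ with probability at least $1-1/j$. The radius of convergence is zero, and every $\mathcal S_\theta$ is a scaling limit of $M_n$ along a subsequence.

We have not treated odd face degrees or higher genus. Beyond Lemma 5.3, the argument also gives no information on the topology of $\mathcal S_\theta$.

## Appendix: Generic maps and identified corners

*Proof of Lemma 4.1.* We use a decomposition into schemes, as in [11]. Constants here may depend on $t_1,\dots,t_m$. By (3.1), $[F]G$ is of order $4^nN^{m/2}$. By (4.1), it suffices to show that there are $O(4^nN^{(m-1)/2})$ marked maps that are not generic.

Replace each branch of the skeleton by a single edge. The resulting *scheme* has $m$ faces, $e$ edges and $e-m+2$ vertices. All its vertices have degree at least three, except possibly $x,y,\rho$. Hence $2e\ge3(e-m+2)-6$, that is, $e\le3m$. Equality requires $x,y,\rho$ to be distinct leaves. In particular, there are finitely many schemes.

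Fix a scheme and its branch lengths, and let $p_i$ be the degree of face $i$ in the skeleton. The map is obtained by placing in each face a forest of $p_i$ plane trees with $k_i-p_i/2$ edges in total. The number of such forests is
$$\frac{p_i}{2k_i}\binom{2k_i}{k_i-p_i/2}=O\big(4^{k_i}N^{-1}e^{-cp_i^2/N}\big)$$
for some $c>0$. Every branch length is at most $\max p_i$.

If the map is not generic, then either $e<3m$, or one of finitely many relations determines one branch length from the others. We therefore sum over at most $3m-1$ free lengths, each contributing a factor $O(\sqrt N)$. The total is $O(4^nN^{-m}N^{(3m-1)/2})$, as required. ∎

*Proof of Lemma 5.2.* For (1), use (2.2). Any limit point $a$ of $X(i)/\sigma=X(j)/\sigma$ belongs to both $\{X_{s-},X_s\}$ and $\{X_{t-},X_t\}$, and $X\ge a$ on $(s,t)$. There are no negative jumps, so $a=X_{t-}$.

For (2), call a time $u$ *special* if $Y$ jumps at $u$, or if $Y\ge Y_{u-}$ near $u$. We first show that, almost surely,
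$$Y_{u-}\ne Y_{v-}\quad\text{for all distinct special times }u,v\text{ on the circle}.\tag{A.1}$$
If $\theta_0=0$ and only finitely many $\theta_i$ are positive, the special times are the jump times. Then (A.1) holds because $U_i-U_j$ has a density.

Otherwise, fix disjoint closed arcs $I,J$ with rational ends. Condition on the increments of $\mathbf b$ within each arc, on the set of $i$ with $U_i\in I\cup J$, and on these $U_i$. In each arc, take either the infimum of $Y$ or its left limit at a given jump. The difference of these two values is a known quantity plus the increment of $Y$ over one of the two complementary arcs.

This increment has no atoms. If $\theta_0>0$, it has an independent nondegenerate Gaussian summand. If $\theta_0=0$, it is a convergent series containing infinitely many independent two-valued terms, all with the same nontrivial probabilities. By Lévy's theorem, a convergent series of independent discrete variables has no atoms when the product of their largest point masses is zero. A countable union over arcs and jumps proves (A.1).

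Now let $s\sim t$ and $a=X_{t-}$. Any $u\in(s,t)$ with $X_{u-}=a$ corresponds to a special time, so there is at most one such $u$. It satisfies $s\sim u\sim t$. By the triangle inequality, we may therefore assume that $X_{u-}>a$ throughout $(s,t)$. By continuity of $D$, it suffices to find corners with $c_i=c_j$ and $(i/n,j/n)$ arbitrarily close to $(s,t)$.

Suppose first that $X_s=a$. Take continuity points $s<u<s'<t'<t$, with $s'$ close to $s$, with $t'$ close to $t$, and with $X_u<\inf_{[s',t']}X$. Let $i$ be the last minimizer of the discrete walk on $[un,t'n]$, and let $j$ be its next visit to the same level. The limiting level exceeds $a=X_{t-}$, and the walk descends by unit steps. So eventually $i\le s'n$ and $t'n\le j\le tn$. By (2.2), $c_i=c_j$.

Suppose instead that $X_{s-}=a<X_s$. Let $i$ be the index just before the discrete jump that converges to the jump at $s$, and let $j$ be the first return to the level $X(i)$. Then $c_i=c_j$ and $\liminf j/n\ge t$. If $t=1$, we are done. If $t<1$, then (A.1) shows that $t$ does not correspond to a special time. So $X$ takes values below $a$ immediately after $t$, and $j/n\to t$. ∎
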